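\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\renewcommand{\L}{\mathbb{L}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Stack}{\mathrm{Stack}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Orth}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Pin}{\mathrm{Pin}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}

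\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Motivic Classes of Classifying Stacks of Spin Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a field of characteristic different from $2$ and $\Spin_n$ the split spin group over $k$.
We prove that $[B\Spin_n]=[\Spin_n]^{-1}$ in the Grothendieck ring of $k$-stacks for every $n\ge 2$.
This refutes a conjecture of Pirisi and Talpo, according to which the equality should fail for all $n\ge 15$.
\end{abstract}

\maketitle

\section{Introduction}

Fix a field $k$ whose characteristic is not $2$. By a \emph{stack} we mean an algebraic stack of finite type over a field, with affine stabilizers. The Grothendieck ring $K_0(\Stack_k)$ is generated by the classes $[X]$ of $k$-stacks, subject to the relations $[X]=[Y]+[X\setminus Y]$ for $Y$ closed in $X$, and $[E]=[X\times\A^r]$ for $E$ a vector bundle of rank $r$ on $X$. Ekedahl \cite[Theorem~1.2]{Ek1} showed that it is obtained from the Grothendieck ring of varieties by inverting $\L:=[\A^1]$ and $\L^i-1$ for all $i\ge 1$.

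If $G$ is a connected linear algebraic group over $\F_q$, then by Lang's theorem the groupoid $BG(\F_q)$ has mass $|G(\F_q)|^{-1}$. This suggests asking for which connected groups $G$ over $k$ one has
\begin{equation}
\label{expected}
[BG]=[G]^{-1}
\end{equation}
in $K_0(\Stack_k)$; see \cite{BD,Ek1}. The formula holds when $G$ is special, i.e., when all $G$-torsors are Zariski-locally trivial, which is the case for $\Spin_n$ with $2\le n\le 6$. Under mild hypotheses on $k$, it was proved by Bergh \cite{Be} for $\PGL_2$ and $\PGL_3$, by Dhillon and Young \cite{DY} for $\SO_n$ with $n$ odd, by Talpo and Vistoli \cite{TV} for all split $\SO_n$, and by Pirisi and Talpo \cite{PT} for $G_2$, $\Spin_7$ and $\Spin_8$. Scavia \cite{Sc} found a non-split torus for which it fails. The corresponding formula for finite groups, $[BG]=1$, is also false in general \cite{Ek2}.

Among split groups, the large spin groups are natural candidates for counterexamples. Their essential dimension grows exponentially \cite{BRV}, and Merkurjev \cite[Conjecture~4.5]{Me} conjectured that $B\Spin_n$ is not retract rational for $n\ge 15$. Pirisi and Talpo \cite[\S1]{PT} conjectured that (\ref{expected}) fails in the same range. We prove that, on the contrary,
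$$[B\Spin_n]=[\Spin_n]^{-1}\qquad\text{for all $n\ge 2$.}$$
We also prove that $[BG]=1$ for every extraspecial $2$-group $G$, assuming for the groups of minus type that $-1$ is a sum of two squares in $k$. Our argument divides by $\L$ and does not decide Merkurjev's conjecture.

The computations in \cite{Be,TV,PT} proceed by cutting a representation of $G$ into pieces with simpler stabilizers. For the vector representation of $\Spin_n$, this leads to the following problem. If $\alpha$ is a Brauer class killed by $2$, let $e(\alpha)$ denote the class of the corresponding $\mu_2$-gerbe. One needs the value of
\begin{equation}
\label{goal}
\int_{\Gm^{2m}} e\bigl((a_1,b_1)+\cdots+(a_m,b_m)\bigr),
\end{equation}
where $(a,b)$ is the class of a quaternion algebra, and the integral means the class of the total space. One would like to integrate out one symbol at a time, but there is no reason for the integral of $e(\alpha+(a,b))$ over $a$ and $b$ to be a multiple of $e(\alpha)$.

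We therefore enlarge the supply of integrands. Let $N(t)$ be the generating series for the stacks of $\alpha$-twisted vector spaces with a nilpotent endomorphism. There are unique classes $\nu_r(\alpha)$ such that $N(t)=\prod_r\zeta_{\nu_r(\alpha)}(t^r)$, where $\zeta$ is the motivic zeta function. The first is $e(\alpha)/(\L-1)$. We do not compute the others, but we show that for $r$ a power of $2$, the integral of $\nu_r(\alpha+(a,b))$ is a linear combination of $\nu_r(\alpha)$ and $\nu_{2r}(\alpha)$, with coefficients independent of $\alpha$. Since $\nu_2(0)=\nu_4(0)=\cdots=0$, this determines (\ref{goal}).

The recurrence comes from counting pairs of anticommuting operators on twisted vector spaces in two ways. The model for this is the count of commuting matrices by Feit and Fine \cite{FF}, in the motivic form given by Bryan and Morrison \cite{BM}. Ordinary matrices which commute up to a root of unity were treated in \cite{CMPS,LB}. Because $2\alpha=0$, twisted vector spaces can also carry bilinear forms, and pencils of such forms provide the additional identities which make the recurrence close up.

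Euler products in the Grothendieck ring of stacks are set up in \S2. They are applied to twisted vector spaces with bilinear forms in \S3 and to hermitian forms and anticommuting operators in \S4, where the recurrence is proved. The results on spin groups and extraspecial groups are deduced in \S5.

\section{Euler products}

For a stack $S$ over an extension field of $k$, let $K(S)$ denote the Grothendieck ring of stacks over $S$, defined by the same relations as above. We abbreviate $K(\Spec F)$ to $K(F)$. If $S$ is an $F$-stack, forgetting the map to $S$ gives a $K(F)$-linear map $\int_S\colon K(S)\to K(F)$. The \emph{value} of $f\in K(S)$ at a point $\Spec F'\to S$, where $F'$ is a field, is its pullback to $K(F')$. Recall from \cite[\S1]{Ek1} that a $\GL_n$-torsor over $S$ has class $[\GL_n]$, which is a unit, and that the classifying stack of a vector group of dimension $n$ has class $\L^{-n}$.

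We call a representable morphism $X\to Y$ a \emph{geometric bijection} if $X(\Omega)\to Y(\Omega)$ is an equivalence for every separably closed field $\Omega$. The following facts are standard; compare \cite{Br,FSS}.

\begin{lem}
\label{points}
An element of $K(S)$ is determined by its values. If $X\to Y$ is a geometric bijection, then $[X]=[Y]$ in $K(Y)$.
\end{lem}

\begin{proof}
Suppose all values of $f$ vanish. By \cite[Proposition~3.5.9]{Kr}, $S$ is stratified by quotients of algebraic spaces by general linear groups. As $[\GL_n]$ is a unit, we may replace $S$ by such a space, and then by an integral scheme. The finitely many relations which show that $f$ vanishes at the generic point extend over an open subset, and we conclude by Noetherian induction.

A fiber of a geometric bijection over a field $F$ has exactly one point over each separably closed extension of $F$. Its point over the separable closure is Galois-invariant, so the reduced fiber is $\Spec F$. Thus all values of $[X]\in K(Y)$ are $1$.
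\end{proof}

We will use this lemma constantly, often without comment, to compute the class of a stack from the fibers of a morphism.

Now let $S$ be a variety. For a stack $X$ over $S$, let $\Sym_S^m X$ denote the \emph{stack} quotient of the $m$-fold fiber power of $X$ by the symmetric group. Its objects over an $S$-scheme $T$ are finite \'etale covers $T'\to T$ of degree $m$ together with an $S$-morphism $T'\to X$. As in \cite{Ek2}, we use the corresponding version of Kapranov's zeta function \cite{Ka},
$$\zeta_X(t):=\sum_{m\ge 0}[\Sym^m_S X]\,t^m\in K(S)[[t]].$$
If $Y\subset X$ is closed, $\Sym^m_S X$ is stratified by the products $\Sym^i_S Y\times_S\Sym_S^{m-i}(X\setminus Y)$. If $E\to X$ is a vector bundle of rank $r$, then $\Sym_S^m E\to \Sym_S^m X$ is a vector bundle of rank $rm$. Hence $\zeta$ extends to a homomorphism $K(S)\to 1+tK(S)[[t]]$, and $\zeta_{\L f}(t)=\zeta_f(\L t)$. Since $\zeta_f(t)=1+ft+\cdots$, the formula
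$$\Exp\Bigl(\sum_{r\ge1} f_rt^r\Bigr):=\prod_{r\ge 1}\zeta_{f_r}(t^r)$$
defines a group isomorphism from $tK(S)[[t]]$ to $1+tK(S)[[t]]$. We denote its inverse by $\Log$. Both maps commute with pullback, in particular with taking values, and with the substitutions $t\mapsto \L^it^j$ for $i\in\Z$ and $j\ge 1$. We do not assume that $K(S)$ is a special $\lambda$-ring.

A \emph{graded stack} over $S$ is a disjoint union $X=\coprod_{r\ge 0}X_r$ of stacks over $S$ with $X_0=S$. We write $X(t):=\sum_r[X_r]t^r$. For any $Y=\coprod_{r\ge1}Y_r$ over $S$, the union $\Sym_S Y$ of all $\Sym_S^mY$ is graded by total degree, and its series is $\Exp(\sum_r[Y_r]t^r)$.

If $X$ is a graded stack over an $F$-variety $C$, we denote by $\Conf X$ the open substack of $\Sym_F (\coprod_{r\ge 1}X_r)$ consisting of families whose members have distinct images in $C$. It is a graded stack over $F$. Its series is a version for stacks of the power structure of Gusein-Zade, Luengo and Melle-Hern\'andez \cite{GLM} and of the motivic Euler product of Bilu \cite{Bi,BH}.

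\begin{lem}
\label{conf}
We have $\Log\, (\Conf X)(t)=\int_C\Log X(t)$.
\end{lem}

\begin{proof}
There are natural morphisms
$$\Conf(X\times_C X')\to\Conf X\times\Conf X',\qquad \Conf(\Sym_C Y)\to \Sym_F Y.$$
The first projects to each factor and discards the members of degree $0$, and the second composes finite \'etale covers. Both are faithful, hence representable. Over a separably closed field $\Omega$, an object of $\Conf X$ assigns to each point of $C(\Omega)$ an object of $X$ above it, of degree $0$ for almost all points. From this description both morphisms are geometric bijections. So both sides of the lemma take fiber products to sums, and they agree when $X=\Sym_CY$.

It therefore suffices to find $Y$ and $Y'$ with $X\times_C\Sym_CY\cong\Sym_CY'$. In degree $r$, the two sides have the form $Y_r\amalg Z_r$ and $Y'_r\amalg Z'_r$, where $Z_r$ and $Z'_r$ involve only $X$ and the $Y_i$, $Y_i'$ with $i<r$. We define recursively $Y_r:=Z'_r$ and $Y'_r:=Z_r$.
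\end{proof}

In positive characteristic, eigenvalues can be inseparable over the ground field, and we must give up some coefficients. For power series $f$ and $g$, we write
$$f(t)\equiv g(t)$$
if the coefficients of $t^r$ agree for all $r$ invertible in $k$. This relation is preserved by the substitutions $t\mapsto\L^it$ and $t\mapsto\L^it^2$. We apply it only to series without constant term, so in characteristic $0$ it is equality.

Let $M$ be a graded stack over $F$. Suppose we are given, for each $r$, a morphism from $M_r$ to the space $\bbP^r$ of effective divisors of degree $r$ on $\bbP^1$. We call the image of an object its \emph{spectrum}. The objects of positive degree whose spectrum is supported at a single geometric point form a closed substack $M'$, to which we give the reduced structure.

\begin{defn}
We say that $M$ has \emph{primary decomposition} if there is a degree-preserving geometric bijection to $M$ from the open substack of $\Sym_F M'$ consisting of families with disjoint spectra.
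\end{defn}

Pulling back each $M_r$ along $\lambda\mapsto r\lambda$, we obtain a graded stack over $\bbP^1$. We denote its fiber over $\lambda$ by $M_{(\lambda)}$ and call it the \emph{local factor} at $\lambda$.

\begin{prop}
\label{euler}
If $M$ has primary decomposition, then
$$\Log M(t)\equiv\int_{\lambda\in\bbP^1}\Log M_{(\lambda)}(t).$$
\end{prop}

\begin{proof}
In characteristic $0$, the maps $\lambda\mapsto r\lambda$ are closed immersions for $r\ge 1$, and this is Lemma~\ref{conf}.

In characteristic $p$, fix $n$ prime to $p$. To compare coefficients of $t^n$, we may discard the $M'_r$ with $r>n$. Choose a power $Q\ge n$ of $p$, and let $\phi\colon\bbP^1\to\bbP^1$ be the map $\lambda\mapsto\lambda^Q$. If $r=p^is$ with $p\nmid s$, then $\mu\mapsto (T^{p^i}-\mu)^s$ extends to a closed immersion $\bbP^1\to\bbP^r$, whose image is the set of divisors $r\lambda$. Thus there is a morphism $M'_r\to\bbP^1$ sending an object with spectrum $r\lambda$ to $\lambda^Q$, and it factors through $\phi$ if $p\nmid r$. This makes $X:=\bbP^1\amalg M'$ a graded stack over $\bbP^1$. If $f$ is the coefficient of $t^n$ in $\Log X(t)$, then by Lemma~\ref{conf} the coefficient of $t^n$ in $\Log M(t)$ is $\int f$.

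Let $\iota\in K(\bbP^1)$ be the class of $\phi$. If $Y\to\bbP^1$ factors through $\phi$ and $m\ge 1$, then the base change of $\phi$ to $\Sym^m_{\bbP^1}Y$ is a geometric bijection, so $[\Sym_{\bbP^1}^mY]=\iota[\Sym_{\bbP^1}^mY]$. In particular $\iota^2=\iota$. The ideal $(\iota)$ is spanned by the classes of such $Y$, so $\Exp$ and $\Log$ descend to $K(\bbP^1)/(\iota)$. Over this quotient, $X(t)$ is a power series in $t^p$, and therefore so is $\Log X(t)$. Hence $f\in(\iota)$, and
$$\int f=\int \iota f=\int\phi^*f.$$
Finally, $\phi^*X_r$ and the pullback of $M_r$ along $\lambda\mapsto r\lambda$ are closed substacks of $M_r\times\bbP^1$ with the same points. So $\phi^*f$ is the coefficient of $t^n$ in $\Log M_{(\lambda)}(t)$.
\end{proof}

In all our applications, $M$ classifies vector bundles with operators and bilinear forms, and the geometric bijection is the direct sum. In families, this means that we push forward along the finite \'etale cover $T'\to T$ and compose the forms with the trace. This functor is faithful, so the morphism is representable. The only thing to check is that over a separably closed field every object is canonically the direct sum of objects of $M'$ with disjoint spectra.

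\section{Twisted vector spaces}

Let $F$ be an extension of $k$, and let $\alpha\in\Br(F)[2]=H^2(F,\mu_2)$ be the class of a $\mu_2$-gerbe $\cG$. An \emph{$\alpha$-bundle} on an $F$-scheme $T$ is a vector bundle on $\cG\times T$ on which $\mu_2$ acts by its non-trivial character; see \cite{Li}. Over a field, we call it an \emph{$\alpha$-space}. The category of $\alpha$-spaces is equivalent to that of finitely generated modules over a central simple algebra of class $\alpha$, so an $\alpha$-space is determined up to isomorphism by its rank.

If $V$ and $V'$ are $\alpha$-bundles, then $\Hom(V,V')$ and $V\otimes V'$ descend to ordinary bundles on $T$. We can therefore speak of operators and bilinear forms on $V$. After a finite separable extension of $F$, all these notions become the usual ones.

Let $\cV_r$ denote the stack of $\alpha$-bundles of rank $r$. Let $\cO^+_r$ and $\cO^-_r$ denote the stacks of such bundles with a non-degenerate symmetric, respectively alternating, form. We write $v_r$ and $o^\pm_r$ for their classes in $K(F)$, and we set
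$$R(t):=\sum_{r\ge0}\L^{r(r-1)/2}v_rt^r.$$
We will also need the following stacks, graded by rank.
\begin{itemize}
\item $E$ classifies $\alpha$-bundles with an endomorphism $g$. The substacks $A$ and $N$ are those where $g$ is invertible and nilpotent respectively.
\item $P$ classifies $\alpha$-bundles with a non-degenerate symmetric form $h$ and a self-adjoint endomorphism $g$. The substack $M^+$ is the one where $g$ is invertible.
\item $M^-$ classifies $\alpha$-bundles with a non-degenerate symmetric form $h$ and a skew-adjoint automorphism $g$.
\end{itemize}
Replacing $g$ by the form $h(g\,\cdot,\cdot)$, we see that $M^\pm_r\cong\cO^+_r\times_{\cV_r}\cO_r^\pm$ and $[P_r]=\L^{r(r+1)/2}o_r^+$. Moreover $[E_r]=\L^{r^2}v_r$, and the Fitting decomposition gives $E(t)=A(t)N(t)$.

\begin{lem}
\label{fiber}
If $X$ and $Y$ are stacks over $\cV_r$, then in $K(F)$ the class $[X]$ is a multiple of $v_r$, and
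$$v_r[X\times_{\cV_r}Y]=[X][Y],\qquad v_r[A_r]=v_r.$$
\end{lem}

\begin{proof}
Let $V$ be an $\alpha$-space of rank $r$ over a field $F'$. Every fiber of the corresponding morphism $\Spec F'\to\cV_r\otimes_F F'$ is a base change of $\Aut V$, so $1=v_r[\Aut V]$ in $K(F')$. Since $\Isom(V,V')\cong\Aut V$ for every $V'$ of rank $r$ over $F'$, Lemma~\ref{points} gives $v_r[\Isom]=1$ in $K(\cV_r\times\cV_r)$. The three assertions follow by pulling this identity back to $X$ (diagonally), to $X\times Y$, and to the diagonal $\cV_r$, and integrating.
\end{proof}

\begin{lem}
\label{hall}
For all $i,j\ge 0$,
\begin{equation}
\label{pentagon}
\L^{ij}v_iv_j=\sum_{l=0}^{\min(i,j)}\L^{-l(i-l)-l(j-l)}\,v_{i-l}v_lv_{j-l}.
\end{equation}
Furthermore,
\begin{equation}
\label{forms}
\sum_{r\ge 0}\L^{r(r-1)/2}o_r^+t^r=\frac{E(t)}{R(t)},\qquad
\sum_{r\ge 0}\L^{r(r+1)/2}o_r^-t^r=\frac{E(t)}{R(\L t)}.
\end{equation}
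\end{lem}

\begin{proof}
The left side of (\ref{pentagon}) is the class of the stack of linear maps from an $\alpha$-bundle of rank $i$ to one of rank $j$. The stratum of maps of rank $l$ is sent to $\cV_{i-l}\times\cV_l\times\cV_{j-l}$ by taking the kernel $V_1$, image $V_2$, and cokernel $V_3$. The fibers are the classifying stacks of the vector groups $\Hom(V_2,V_1)\oplus\Hom(V_3,V_2)$. This proves (\ref{pentagon}).

In the same way, stratifying all symmetric or all alternating forms by the rank $j$ of the radical gives
$$\L^{r(r\pm1)/2}v_r=\sum_{i+j=r}\L^{-ij}o_i^\pm v_j.$$
Multiplying by $\L^{r(r\mp1)/2}$, we obtain
$$\L^{r^2}v_r=\sum_{i+j=r}\bigl(\L^{i(i\mp1)/2}o_i^\pm\bigr)\bigl(\L^{j(j\mp1)/2}v_j\bigr),$$
which is (\ref{forms}).
\end{proof}

We recall some classical identities. Write $(z)_s:=(1-z)\cdots(1-z^s)$, and define $\theta(u)$ and the Rogers--Szeg\H{o} polynomials $H_s$ by
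$$\theta(u):=\sum_{s\ge0}\frac{u^s}{(z)_s},\qquad \theta(u)\theta(\xi u)=\sum_{s\ge 0}H_s(\xi)\frac{u^s}{(z)_s}.$$
Then $\theta(zu)=(1-u)\theta(u)$. Euler's formula \cite[Corollary~2.2]{An} and the $q$-analogue of Mehler's formula \cite{Ca} state that
\begin{gather}
\label{Euler}
\theta(u)^{-1}=\sum_{s\ge0}z^{s(s-1)/2}\frac{(-u)^s}{(z)_s},\\
\label{Mehler}
\sum_{s\ge0}H_s(\xi)H_s(\eta)\frac{u^s}{(z)_s}=\frac{\theta(u)\theta(\xi u)\theta(\eta u)\theta(\xi\eta u)}{\theta(\xi\eta u^2)}.
\end{gather}
These are identities of power series in $u$ over the ring obtained from $\Z[z,\xi,\eta]$ by inverting all $(z)_s$. They therefore hold in every commutative ring in which the $(z)_s$ are units.

\begin{prop}
\label{series}
In $K(F)[[t]]$, we have $P(t)=E(\L t)/R(\L t)$ and
$$M^+(t)=\frac{E(\L t)N(t)}{R(\L t)^2N(\L t^2)},\qquad
M^-(t)=\frac{E(t)N(t)}{R(t)R(\L t)N(t^2)}.$$
If $\alpha=0$, then also $E(t)=N(\L t)$.
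\end{prop}

\begin{proof}
The formula for $P$ follows from (\ref{forms}). It suffices to verify the others in each localization of $K(F)$ at a prime ideal, and for the rest of the proof we work in such a local ring. If $v_r=0$ for all $r>0$, then by Lemma~\ref{fiber} every series in question is $1$.

Otherwise, let $d$ be the least positive integer with $v_d\neq0$. For $i=j=d$, equation (\ref{pentagon}) reads $\L^{d^2}v_d^2=v_d^2+v_d$. Thus $(\L^{d^2}-1)v_d$ is a non-zero idempotent and must equal $1$. (For conics, idempotents of this kind reflect the relation $[C]^2=[C][\bbP^1]$ used by Koll\'ar \cite{Ko}.) Taking $i=d$ and $j\ge d$ in (\ref{pentagon}) and dividing by $v_d$, we get
$$(\L^{dj}-1)v_j=\L^{-d(j-d)}v_{j-d}.$$
Set
$$u:=t^d,\qquad z:=\L^{-d^2},\qquad \xi:=-\L^{-d(d+1)/2},\qquad\eta:=\L^d\xi,$$
so that $\xi\eta=z$. By induction, $v_r=0$ if $d\nmid r$, while $v_{ds}=z^{s^2}/(z)_s$ is a unit. By Lemma~\ref{fiber}, all our series are series in $u$, and $A(t)=(1-u)^{-1}$. Using (\ref{Euler}), we find
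\begin{equation}
\label{thetas}
\begin{aligned}
E(t)&=\theta(u),&\qquad N(t)&=\theta(zu),\\
R(t)&=\theta(\xi u)^{-1},& R(\L t)&=\theta(\eta u)^{-1}.
\end{aligned}
\end{equation}
For $r=ds$, equation (\ref{forms}) now gives
$$o_r^+=\L^{-r(r-1)/2}\frac{H_s(\xi)}{(z)_s},\qquad o_r^-=\L^{-r(r+1)/2}\frac{H_s(\eta)}{(z)_s}.$$
By Lemma~\ref{fiber}, $[M_r^\pm]=o_r^+o_r^\pm/v_r$. As $z^{s^2}=\L^{-r^2}$, this means
$$M^+(t)=\sum_{s\ge 0} H_s(\xi)^2\frac{(\L^du)^s}{(z)_s},\qquad M^-(t)=\sum_{s\ge 0}H_s(\xi)H_s(\eta)\frac{u^s}{(z)_s}.$$
Hence, by (\ref{Mehler}),
$$M^+(t)=\frac{\theta(\L^du)\theta(\eta u)^2\theta(zu)}{\theta(z\L^du^2)},\qquad
M^-(t)=\frac{\theta(u)\theta(\xi u)\theta(\eta u)\theta(zu)}{\theta(zu^2)}.$$
In view of (\ref{thetas}), these are the asserted formulas. If $\alpha=0$, then $v_1=[B\Gm]$ is a unit, so $d=1$, and (\ref{thetas}) gives $E(t)=N(\L t)$.
\end{proof}

The identities of Proposition~\ref{series} do not involve $d$. They hold in $K(F)[[t]]$ itself, so we may apply $\Log$ to them.

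\begin{defn}
We define $\nu_r(\alpha)\in K(F)$ by
$$\nu(\alpha;t)=\sum_{r\ge1}\nu_r(\alpha)t^r:=\Log N(t).$$
\end{defn}

When $\alpha$ is fixed, we write simply $\nu(t)$. The same definition applies to a $\mu_2$-gerbe over a variety $S$. It gives elements of $K(S)$ whose value at each point depends only on the Brauer class at that point.

The gerbe $\cG$ is isomorphic to $\cO_1^+$, which is a $\Gm$-torsor over $\cV_1$. Since $\nu_1(\alpha)=v_1$, the class $e(\alpha):=[\cG]$ satisfies
\begin{equation}
\label{gerbe}
e(\alpha)=(\L-1)\nu_1(\alpha),\qquad e(0)=1.
\end{equation}

\begin{prop}
\label{logs}
If $r>1$ is invertible in $k$, then $\nu_r(0)=0$. For every $\alpha$,
\begin{align*}
(\L+1)\Log M^-(t)\equiv{}&(\L^2+1)\nu(t)-\L\nu(\L t)-\L\nu(\L^{-1}t)\\
&-(\L+1)\nu(t^2)+\L\nu(\L t^2)+\L\nu(\L^{-1}t^2).
\end{align*}
\end{prop}

\begin{proof}
Define the spectrum of an object of $E$, $P$, or $M^+$ by the characteristic polynomial of $g$. All three stacks have primary decomposition, since the primary components of a self-adjoint operator are mutually orthogonal. Subtracting $\lambda$ from $g$, we see that the local factor of $E$ at every $\lambda\in\A^1$ has series $N(t)$. At $\infty$ it has series $1$. By Proposition~\ref{euler},
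\begin{equation}
\label{logE}
\Log E(t)\equiv\L\nu(t).
\end{equation}
If $\alpha=0$, the left side is $\nu(\L t)$, so $(\L^r-\L)\nu_r(0)=0$. This proves the first assertion.

Likewise, the local factors of $P$ at points of $\A^1$ and those of $M^+$ at points of $\Gm$ are all isomorphic to $P_{(0)}$, and the remaining local factors are trivial. Therefore
$$\L\Log M^+(t)\equiv(\L-1)\Log P(t).$$
Put $\rho(t):=\Log R(\L t)$. By Proposition~\ref{series} and (\ref{logE}), this congruence says
$$\L\bigl(\L\nu(\L t)+\nu(t)-2\rho(t)-\nu(\L t^2)\bigr)\equiv(\L-1)\bigl(\L\nu(\L t)-\rho(t)\bigr),$$
or equivalently
\begin{equation}
\label{rho}
(\L+1)\rho(t)\equiv\L\bigl(\nu(\L t)+\nu(t)-\nu(\L t^2)\bigr).
\end{equation}
By Proposition~\ref{series} again,
$$\Log M^-(t)\equiv(\L+1)\nu(t)-\nu(t^2)-\rho(t)-\rho(\L^{-1}t).$$
Multiplying by $\L+1$ and using (\ref{rho}) twice gives the second assertion.
\end{proof}

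\section{Quaternion symbols}

We keep the field $F$ and the class $\alpha$. For units $a$ and $b$ on an $F$-scheme, $(a,b)$ denotes the cup product of their Kummer classes in $H^2(-,\mu_2)$. The goal of this section is the following recurrence.

\begin{thm}
\label{recurrence}
If $r\ge 1$ is invertible in $k$, then in $K(F)$,
\begin{multline*}
\int_{a,b\in\Gm}\nu_r\bigl(\alpha+(a,b)\bigr)=\L^{1-r}(\L^r-1)^2\,\nu_r(\alpha)\\
-\L^{1-2r}(\L^{2r-1}-1)(\L^{2r+1}-1)\,\nu_{2r}(\alpha).
\end{multline*}
\end{thm}

For a field-valued point $a$ of $\Gm$, let $Z_a\subset\A^1$ be the subscheme $\lambda^2=a$. Let $\cW_{a,r}$ be the stack of $\alpha$-bundles $W$ of rank $2r$ with an operator $x$ such that $x^2=a$ and the two eigenbundles $W_1$, $W_2$ of $x$, which are defined \'etale locally, both have rank $r$. The condition on ranks is automatic if $x$ is skew-adjoint for a non-degenerate form or anticommutes with an automorphism.

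We call a bilinear form on $W$ \emph{sesquilinear} if $x$ is skew-adjoint for it, and \emph{hermitian} if it is also symmetric. A sesquilinear form vanishes on each $W_i$, so \'etale locally a hermitian form is the same as a linear map $W_1\to W_2^\vee$. We introduce three graded stacks, whose parts of degree $r$ classify objects $(W,x)$ of $\cW_{a,r}$ with the following additional data:
\begin{itemize}
\item for $Y_a$, an automorphism $y$ of $W$ with $xy=-yx$;
\item for $S_a$, a non-degenerate sesquilinear form $s$;
\item for $U_a$, a non-degenerate hermitian form $h$ and a nilpotent self-adjoint operator $\epsilon$ commuting with $x$.
\end{itemize}
These are the fibers of graded stacks over $\Gm$. By Lemma~\ref{points}, identities which hold for every $a$ can be integrated over $\Gm$.

\begin{lem}
\label{YS}
We have $Y_a(t)=S_a(t)$.
\end{lem}

\begin{proof}
Over a field-valued point $(W,x)$ of $\cW_{a,r}$, the fibers of $Y_a$ and $S_a$ are both torsors under the unit group of the algebra $\End(W,x)$. By Hilbert's Theorem 90, both torsors are trivial, so the fibers are isomorphic.
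\end{proof}

\begin{lem}
\label{three}
We have
\begin{align}
\label{logY}
\Log Y_a(t)&\equiv\int_{b\in\Gm}\nu\bigl(\alpha+(a,b);t\bigr),\\
\label{logS}
\Log S_a(t)&\equiv(\L+1-[Z_a])\Log U_a(t),\\
\label{logM}
\Log M^-(t)&\equiv\int_{a\in\Gm}\Log U_a(t^2).
\end{align}
\end{lem}

\begin{proof}
Each of these is an instance of Proposition~\ref{euler}. We identify the local factors only up to nilpotents in the structure sheaf, which do not affect their classes. If $\epsilon$ is a nilpotent operator, $(1+\epsilon)^{\pm1/2}$ is defined by the binomial series, whose coefficients lie in $\Z[1/2]$.

For $Y_a$, the restrictions of $y^2$ to $W_1$ and $W_2$ are conjugate by $y$, and we define the spectrum by their common characteristic polynomial. As $y^2$ commutes with $x$ and $y$, its primary components give a primary decomposition. The local factors at $0$ and $\infty$ are trivial. In the local factor at $b\in\Gm$, we have $y^2=b(1+\epsilon)$ with $\epsilon$ nilpotent. The operator $y_0:=y(1+\epsilon)^{-1/2}$ satisfies $y_0^2=b$ and $xy_0=-y_0x$. Thus $W$ is a module over the quaternion algebra $(a,b)$, and $\epsilon$ is a nilpotent endomorphism of this module. Conversely, any such data determine $y=y_0(1+\epsilon)^{1/2}$.

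Let $\Pi$ be the $(a,b)$-space of rank $2$, whose endomorphism algebra is this quaternion algebra. The Morita equivalence $V\mapsto\Pi\otimes V$ identifies $(\alpha+(a,b))$-bundles of rank $r$ with $\alpha$-bundles of rank $2r$ carrying a module structure. So the local factor at $b$ is the stack $N$ for the class $\alpha+(a,b)$, which proves (\ref{logY}).

For $S_a$, separating the symmetric and skew-symmetric parts of $s$, we can write uniquely
$$s(v,w)=h_1(v,w)+h_2(xv,w)$$
with $h_1$ and $h_2$ hermitian. Regard $h_1$ and $h_2$ as maps $W_1\to W_2^\vee$. Then $s$ is non-degenerate if and only if both maps $h_1\pm\sqrt a\,h_2$ are invertible. We define the spectrum as the divisor of points $(\lambda:\mu)\in\bbP^1$ cut out by $\det(\mu h_1-\lambda h_2)$. Exchanging $W_1$ and $W_2$ transposes the maps, so this is well defined. Over a separably closed field, we can use $h_1+\sqrt a\,h_2$ to identify $W_2^\vee$ with $W_1$. An object of $S_a$ then becomes a vector space with the single operator $h_2$, whose primary components give a primary decomposition.

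The local factors at points of $Z_a$ are trivial. At $\lambda\in\A^1\setminus Z_a$, the local factor consists of the objects for which $h_2$ is non-degenerate and
$$h_1(v,w)=h_2((\lambda+\epsilon)v,w)$$
with $\epsilon$ nilpotent. The form $h_1$ is hermitian exactly when $\epsilon$ is self-adjoint and commutes with $x$, so this local factor is $U_a$. The same holds at $\infty$, where $h_1$ is non-degenerate and $h_2(v,w)=h_1(\epsilon v,w)$. This proves (\ref{logS}).

An object of $M^-$ carries a non-degenerate alternating form, so it has even rank, and we regrade $M^-$ by half the rank. The characteristic polynomial of the skew-adjoint operator $g$ has the form $f(T^2)$, and we define the spectrum by $f$. The primary components of the self-adjoint operator $g^2$ give a primary decomposition. The local factors at $0$ and $\infty$ are trivial. At $a\in\Gm$, we have $g^2=a(1+\epsilon)$ with $\epsilon$ nilpotent and self-adjoint. Then $x:=g(1+\epsilon)^{-1/2}$ is skew-adjoint, commutes with $\epsilon$, and satisfies $x^2=a$. Conversely, $x$ and $\epsilon$ determine $g=x(1+\epsilon)^{1/2}$. So the local factor is $U_a$, and returning to the grading by rank gives (\ref{logM}).
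\end{proof}

\begin{proof}[Proof of Theorem~\ref{recurrence}]
If $a=\lambda^2$, then $W=W_1\oplus W_2$, and an object of $U_a$ is the same as the $\alpha$-bundle $W_1$ with a nilpotent operator. Hence
$$\int_{a\in\Gm}[Z_a]\Log U_a(t)=\int_{\lambda\in\Gm}\Log U_{\lambda^2}(t)=(\L-1)\nu(t).$$
By Lemmas~\ref{YS} and~\ref{three},
\begin{align*}
\int_{a,b\in\Gm}\nu\bigl(\alpha+(a,b);t^2\bigr)&\equiv\int_{a\in\Gm}(\L+1-[Z_a])\Log U_a(t^2)\\
&\equiv(\L+1)\Log M^-(t)-(\L-1)\nu(t^2).
\end{align*}
By Proposition~\ref{logs}, the coefficient of $t^{2r}$ in the last expression is
$$(\L^{1+r}-2\L+\L^{1-r})\,\nu_r(\alpha)+(\L^2+1-\L^{1+2r}-\L^{1-2r})\,\nu_{2r}(\alpha).$$
Factoring the two coefficients gives the theorem.
\end{proof}

\begin{cor}
\label{symbols}
For every $m\ge 0$, we have in $K_0(\Stack_k)$
$$\int_{\Gm^{2m}}e\bigl((a_1,b_1)+\cdots+(a_m,b_m)\bigr)=(\L-1)^{2m}.$$
\end{cor}

\begin{proof}
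Let $\alpha_m:=\sum_{i\le m}(a_i,b_i)$. We claim that for every power $r\ge 1$ of $2$,
$$\int_{\Gm^{2m}}\nu_r(\alpha_m)=(\L-1)^{2m}\nu_r(0).$$
This is clear for $m=0$. Assume it for $m$, apply Theorem~\ref{recurrence} to $\alpha_m$ at each field-valued point of $\Gm^{2m}$, and integrate. Since $\nu_{2r}(0)=0$, we obtain
$$\int_{\Gm^{2m+2}}\nu_r(\alpha_{m+1})=(\L-1)^{2m}\,\L^{1-r}(\L^r-1)^2\,\nu_r(0).$$
For $r=1$ the right side is $(\L-1)^{2m+2}\nu_1(0)$, and for $r>1$ it is $0$. This proves the claim, and the corollary is the case $r=1$, by (\ref{gerbe}).
\end{proof}

\section{The main theorem}

Let $\Orth_n$, $\SO_n$ and $\Spin_n$ be the groups of the split quadratic form of dimension $n$, by which we mean a sum of hyperbolic planes, together with $\langle1\rangle$ if $n$ is odd.

\begin{thm}
\label{main}
Let $k$ be a field of characteristic different from $2$. For every $n\ge2$, we have
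$$[B\Spin_n]=[\Spin_n]^{-1}$$
in $K_0(\Stack_k)$.
\end{thm}

\begin{proof}
Talpo and Vistoli \cite{TV} proved that $[B\SO_n]=[\SO_n]^{-1}$ over every such field, and the Bruhat decomposition shows that $[\Spin_n]=[\SO_n]$. It is therefore enough to prove $[B\Spin_n]=[B\SO_n]$. To reduce this to Corollary~\ref{symbols}, we stratify the vector representation, as in \cite{TV,PT}.

We regard $B\Orth_n$ as the stack of non-degenerate quadratic forms of dimension $n$. Such a form $q$ over a field has a signed discriminant $\delta(q)$ and a Clifford invariant $c(q)$. The latter is the Brauer class of the Clifford algebra $C(q)$ if $n$ is even, and of its even part $C_0(q)$ if $n$ is odd. Both invariants depend only on the Witt class of $q$ \cite[Chapter~V, \S3]{La}. The fiber of $B\SO_n\to B\Orth_n$ over $q$ is $Z_{\delta(q)}$, and over this fiber $B\Spin_n\to B\SO_n$ is a $\mu_2$-gerbe of class $c(q)$ \cite[\S31]{KMRT}. Thus $[B\Spin_n]-[B\SO_n]\in K(B\Orth_n)$ has at $q$ the value
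$$D(q):=[Z_{\delta(q)}]\,\bigl(e(c(q))-1\bigr),$$
which depends only on the Witt class of $q$. For the form of dimension $0$, the same formula gives $D=0$. For $n,j\ge0$, define
$$I(n,j):=\int_{(q,a)\in B\Orth_n\times\Gm^j}D\bigl(q\perp\langle a_1,\ldots,a_j\rangle\bigr).$$
We prove by induction on $n$ that $I(n,j)=0$ for all $j$. The case $j=0$ is the theorem.

Suppose $n=0$. We may assume $j\ge1$, so that $j=2m+1$ or $j=2m+2$. The functions
$$\delta_i:=(-1)^{i(i-1)/2}a_1\cdots a_i,\qquad 1\le i\le j,$$
are coordinates on $\Gm^j$. Let $T$ be the double cover $\lambda^2=\delta_j$, a torus with coordinates $\delta_1,\ldots,\delta_{j-1},\lambda$. For $q=\langle a_1,\ldots,a_j\rangle$, we have $I(0,j)=\int_T(e(c(q))-1)$.

Let $f_i\in C(q)$ be the product of the first $i$ vectors of the standard basis. Then $f_i^2=\delta_i$. For $i<l$, the elements $f_i$ and $f_l$ anticommute if $i$ is odd and $l$ is even, and commute otherwise. It follows that the pairs $f_{2i-1}f_{2i+1}$, $f_{2i}$, for $1\le i\le m$, generate mutually commuting quaternion subalgebras of $C_0(q)$. Let $\Lambda$ be their tensor product. Comparing dimensions, $C_0(q)=\Lambda$ if $j$ is odd. If $j$ is even, then $C_0(q)$ is the tensor product of $\Lambda$ with the quadratic algebra generated by $f_j$. At points of $T$ this is $\Lambda\times\Lambda$, and then $C(q)$ is Brauer equivalent to $\Lambda$ \cite[Chapter~V, Theorem~2.5]{La}. In both cases, at every point of $T$,
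$$c(q)=\sum_{i=1}^m(\delta_{2i-1}\delta_{2i+1},\,\delta_{2i}).$$
The $2m$ entries of these symbols, together with $\lambda$, and with $\delta_{2m+1}$ if $j$ is even, form a system of coordinates on $T$. By Corollary~\ref{symbols}, $\int_Te(c(q))=(\L-1)^j=[T]$, so $I(0,j)=0$.

Now suppose $n\ge1$. The stack of pairs $(q,v)$, where $v$ is a non-zero vector, has class $\L^n-1$ over $B\Orth_n$. The open substack where $q(v)\neq0$ is isomorphic to $B\Orth_{n-1}\times\Gm$, via the decomposition $q\cong q|_{v^\perp}\perp\langle q(v)\rangle$. Its complement is empty if $n=1$. If $n\ge2$, the complement maps to $B\Orth_{n-2}$ by passing to $v^\perp/\langle v\rangle$. This preserves the Witt class, and the fibers are classifying stacks of vector groups of dimension $n-2$. Therefore
$$(\L^n-1)\,I(n,j)=I(n-1,j+1)+\L^{2-n}I(n-2,j),$$
where the last term is omitted if $n=1$. The right side vanishes by the induction hypothesis, and $\L^n-1$ is a unit.
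\end{proof}

The same integral gives the classes of the extraspecial groups.

\begin{thm}
\label{extraspecial}
Let $k$ be a field of characteristic different from $2$ and $G$ an extraspecial $2$-group. If $G$ is of minus type, assume that $-1$ is a sum of two squares in $k$. Then $[BG]=1$ in $K_0(\Stack_k)$.
\end{thm}

\begin{proof}
The group $G$ is a central extension of $\mu_2^{2m}$ by $\mu_2$. In a suitable basis $x_1,y_1,\ldots,x_m,y_m$ of characters, the class of the extension is $\sum_ix_iy_i$ if $G$ is of plus type, and $x_1^2+y_1^2+\sum_ix_iy_i$ if it is of minus type. The Kummer morphism $\Gm^{2m}\to B\mu_2^{2m}$ is a $\Gm^{2m}$-torsor. Thus $(\L-1)^{2m}[BG]$ is the class of the pullback of $BG$ to $\Gm^{2m}$, which is a $\mu_2$-gerbe. For plus type, its Brauer class is $\sum_i(a_i,b_i)$. For minus type, the first symbol is replaced by
$$(a_1,a_1)+(b_1,b_1)+(a_1,b_1)=(-a_1,-b_1)+(-1,-1),$$
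and $(-1,-1)=0$ by hypothesis. In either case Corollary~\ref{symbols} applies.
\end{proof}

Finally, let $\Delta_n\subset\Pin_n$ be the inverse image of the diagonal matrices in the orthogonal group of a sum of $n$ squares. Pirisi and Talpo \cite[\S4]{PT} showed that, when $\sqrt{-1}\in k$, formula (\ref{expected}) holds for all $\Spin_n$ with $n\ge 2$ if and only if $[B\Delta_n]=1$ for all $n$. Over such fields, Theorem~\ref{main} therefore also gives $[B\Delta_n]=1$ for every $n$.

\begin{thebibliography}{CMPS}

\bibitem[An]{An} G.~E. Andrews, \emph{The theory of partitions}, Addison-Wesley, 1976.

\bibitem[BD]{BD} K.~Behrend and A.~Dhillon, On the motivic class of the stack of bundles, \emph{Adv. Math.} \textbf{212} (2007), 617--644.

\bibitem[Be]{Be} D.~Bergh, Motivic classes of some classifying stacks, \emph{J. London Math. Soc.} \textbf{93} (2016), 219--243.

\bibitem[Bi]{Bi} M.~Bilu, Motivic Euler products and motivic height zeta functions, \emph{Mem. Amer. Math. Soc.} \textbf{282} (2023).

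\bibitem[BH]{BH} M.~Bilu and S.~Howe, Motivic Euler products in motivic statistics, \emph{Algebra Number Theory} \textbf{15} (2021), 2195--2259.

\bibitem[Br]{Br} T.~Bridgeland, An introduction to motivic Hall algebras, \emph{Adv. Math.} \textbf{229} (2012), 102--138.

\bibitem[BRV]{BRV} P.~Brosnan, Z.~Reichstein, and A.~Vistoli, Essential dimension, spinor groups, and quadratic forms, \emph{Ann. of Math.} \textbf{171} (2010), 533--544.

\bibitem[BM]{BM} J.~Bryan and A.~Morrison, Motivic classes of commuting varieties via power structures, \emph{J. Algebraic Geom.} \textbf{24} (2015), 183--199.

\bibitem[Ca]{Ca} L.~Carlitz, Some polynomials related to theta functions, \emph{Ann. Mat. Pura Appl.} (4) \textbf{41} (1956), 359--373.

\bibitem[CMPS]{CMPS} A.~Cazzaniga, A.~Morrison, B.~Pym, and B.~Szendr\H{o}i, Motivic Donaldson--Thomas invariants of some quantized threefolds, \emph{J. Noncommut. Geom.} \textbf{11} (2017), 1115--1139.

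\bibitem[DY]{DY} A.~Dhillon and M.~B. Young, The motive of the classifying stack of the orthogonal group, \emph{Michigan Math. J.} \textbf{65} (2016), 189--197.

\bibitem[Ek1]{Ek1} T.~Ekedahl, The Grothendieck group of algebraic stacks, arXiv:0903.3143.

\bibitem[Ek2]{Ek2} T.~Ekedahl, A geometric invariant of a finite group, arXiv:0903.3148.

\bibitem[FSS]{FSS} R.~Fedorov, A.~Soibelman, and Y.~Soibelman, Motivic classes of moduli of Higgs bundles and moduli of bundles with connections, \emph{Commun. Number Theory Phys.} \textbf{12} (2018), 687--766.

\bibitem[FF]{FF} W.~Feit and N.~J. Fine, Pairs of commuting matrices over a finite field, \emph{Duke Math. J.} \textbf{27} (1960), 91--94.

\bibitem[GLM]{GLM} S.~M. Gusein-Zade, I.~Luengo, and A.~Melle-Hern\'andez, A power structure over the Grothendieck ring of varieties, \emph{Math. Res. Lett.} \textbf{11} (2004), 49--57.

\bibitem[Ka]{Ka} M.~Kapranov, The elliptic curve in the S-duality theory and Eisenstein series for Kac--Moody groups, arXiv:math/0001005.

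\bibitem[KMRT]{KMRT} M.-A. Knus, A.~Merkurjev, M.~Rost, and J.-P. Tignol, \emph{The book of involutions}, Amer. Math. Soc., 1998.

\bibitem[Ko]{Ko} J.~Koll\'ar, Conics in the Grothendieck ring, \emph{Adv. Math.} \textbf{198} (2005), 27--35.

\bibitem[Kr]{Kr} A.~Kresch, Cycle groups for Artin stacks, \emph{Invent. Math.} \textbf{138} (1999), 495--536.

\bibitem[La]{La} T.~Y. Lam, \emph{Introduction to quadratic forms over fields}, Amer. Math. Soc., 2005.

\bibitem[LB]{LB} L.~Le Bruyn, Brauer--Severi motives and Donaldson--Thomas invariants of quantized 3-folds, arXiv:1604.08556.

\bibitem[Li]{Li} M.~Lieblich, Twisted sheaves and the period-index problem, \emph{Compos. Math.} \textbf{144} (2008), 1--31.

\bibitem[Me]{Me} A.~S. Merkurjev, Invariants of algebraic groups and retract rationality of classifying spaces, in \emph{Algebraic groups: structure and actions}, Proc. Sympos. Pure Math. \textbf{94}, Amer. Math. Soc., 2017, 277--294.

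\bibitem[PT]{PT} R.~Pirisi and M.~Talpo, On the motivic class of the classifying stack of $G_2$ and the spin groups, \emph{Int. Math. Res. Not.} (2019), 3265--3298; arXiv:1702.02649.

\bibitem[Sc]{Sc} F.~Scavia, On the motivic class of an algebraic group, \emph{Algebra Number Theory} \textbf{14} (2020), 855--866.

\bibitem[TV]{TV} M.~Talpo and A.~Vistoli, The motivic class of the classifying stack of the special orthogonal group, \emph{Bull. London Math. Soc.} \textbf{49} (2017), 818--823; arXiv:1609.07864.

\end{thebibliography}

\end{document}
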